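# A short proof of the superdiffusive central limit theorem in a critically correlated incompressible drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** Armstrong, Bou-Rabee and Kuusi proved a quenched invariance principle, with diffusivity $(c_*\log t)^{1/2}$, for a Brownian particle in an incompressible drift with a log-correlated stream matrix. We give a short proof of their main theorem, under the same hypotheses and including its quantitative statements. Only classical elliptic and martingale estimates are quoted. The proof also reduces the error in the diffusivity from $(\log t)^{1/4+\delta}$ to a power of $\log\log t$.

## 1. Introduction

### 1.1 The theorem

Let $d\ge2$, $\nu\in(0,1]$ and $\square_n=(-3^n/2,3^n/2)^d$. The *shells* $j_0,j_1,\dots$ are stationary random fields of skew-symmetric $d\times d$ matrices. We make exactly the assumptions of [ABK].

- **(J1)** $j_n$ has range of dependence $3^n\sqrt d$.
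- **(J2)** The shells are independent.
- **(J3)** $j_n\in C^{1,1}_{\rm loc}$, and for $t\ge1$,
$$\mathbb P\big[\|j_n\|_{L^\infty(\square_n)}+\sqrt d\,3^n\|\nabla j_n\|_{L^\infty(\square_n)}+d\,9^n\|\nabla^2j_n\|_{L^\infty(\square_n)}>t\big]\le e^{-t^2}.$$
- **(J4)** The law of $(j_n)$ is invariant under negation, and under $j_n\mapsto O^tj_n(O\,\cdot)O$ for each signed permutation matrix $O$.
- **(J5)** Let $\Pi=\nabla\Delta^{-1}\nabla\cdot$ be the orthogonal projection of stationary vector fields onto gradients. There are $c_*,\breve A\in(0,\infty)$ such that, for $n<m$ and $|e|=1$,
$$\Big|\,\mathbb E\Big|\Pi\Big(\sum_{l=n+1}^mj_le\Big)(0)\Big|^2-\gamma(m-n)\Big|\le\breve A,\qquad\gamma:=c_*\log3 .$$

Let $f=\sum_n\nabla\cdot j_n$, and let $X$ solve
$$dX_t=f(X_t)\,dt+\sqrt{2\nu}\,dW_t .$$
Write $\mathbf P^x,\mathbf E^x$ for its law and expectation given $f$, with $X_0=x$. Set
$$\mathrm{Err}_t=\Big|\frac1t\mathbf E^0|X_t|^2-2d\sqrt{c_*\log t}\Big|+\frac1t\big|\mathbf E^0X_t\big|^2 .$$
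Constants $C,c>0$ depend only on $(d,\nu,c_*,\breve A)$, unless a subscript indicates otherwise.

**Theorem 1.** *Assume (J1)–(J5).*

**(a)** *For each starting point and $\mathbb P$-almost every $f$,*
$$|\log\varepsilon^2|^{-1/4}\,\varepsilon X_{\cdot/\varepsilon^2}\ \Rightarrow\ \sqrt{2c_*^{1/2}}\;W\qquad(\varepsilon\to0)$$
*in $C([0,\infty);\mathbb R^d)$ with the locally uniform topology.*

**(b)** *For $t\ge10$ and $1\le\xi\le(\log t)(\log\log t)^{-27}$,*
$$\mathbb P\big[\mathrm{Err}_t>C(\log\log t)^{16}\sqrt\xi\,\big]\le Ce^{-\xi}.$$

**(c)** *For $t\ge10$ and $1\le p<\infty$, we have $\mathbb E[\mathrm{Err}_t^p]^{1/p}\le C_p(\log\log t)^{16}$.*

The main theorem of [ABK], Theorem A there, consists of (a) and the following bounds, for $0<\delta<\frac14$ and $0<\beta<4\delta$:
$$\mathbb P\big[\mathrm{Err}_t>C_{\beta,\delta}(\log t)^{\frac14+\delta}\big]\le C_{\beta,\delta}\,e^{-(\log t)^\beta/C_{\beta,\delta}},\qquad \mathbb E[\mathrm{Err}_t^p]^{1/p}\le C_{p,\delta}(\log t)^{\frac14+\delta}.$$
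The first follows from (b) with $\xi=(\log t)^\beta$, since $\beta<1$ and $\beta/2<\frac14+\delta$. Bounded values of $t$ are absorbed in the constant. The second follows from (c).

### 1.2 Previous results

For the curl of the two-dimensional Gaussian free field, Tóth and Valkó [TV] proved annealed superdiffusivity. Cannizzaro, Haunschmid-Sibitz and Toninelli [CHT] obtained the rate $\sqrt{\log t}$ up to powers of $\log\log t$, in the sense of Laplace transforms. Chatzigeorgiou, Morfe, Otto and Wang [CMOW] obtained it up to constants, which become sharp as the Péclet number tends to zero. Morfe, Otto and Wagner [MOW] simplified that argument and extended it to all dimensions. These results are annealed and concern Gaussian drifts.

To my knowledge, the only proof of the quenched theorem is that of [ABK]. It relies on the high-contrast homogenization theory of Armstrong and Kuusi [AK1]. That theory has since been given a streamlined exposition for symmetric coefficients [AK2] and has been sharpened [AKL]. The method of [ABK] has been extended to power-law superdiffusion in [ABK2].

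### 1.3 What is new

The new contributions are the proof and the sharper bounds (b) and (c). At scale $3^m$ we follow two numbers, a diffusivity $\lambda_m$ and a contrast $\theta_m\ge1$. There are three main steps.

1. **Upper bounds propagate by themselves** (Section 4). We use the first-order trial fields of [CMOW] and [ABK, §5], but in finite volume and before any homogenization is known. The estimate applies to arbitrary upper bounds, which we may choose to lie in the perturbative regime. This gives $\lambda_m\approx\sqrt m$ up to logarithms for every $\nu$. The same lemma later gives the sharp constant, so the separate lower bound of [ABK, §3] is not needed.

2. **The contrast contracts** (Section 5). The mechanism, an additivity defect combined with a div-curl argument, is due to [AK1]. With three widely separated scales it gives one inequality, valid at every contrast and with the larger shells present. This replaces the use of [AK1] and [ABK, §4]. No pigeonhole argument or Besov norm is required.

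3. **Pointwise homogenization follows by duality** (Section 7). We test the adjoint equation with a logarithm, in the spirit of Nash [N] and Boccardo–Gallouët [BG]. This replaces the large-scale regularity theory.

The passage to the diffusion follows the martingale computation of [ABK, §8], but needs no parabolic homogenization or whole-space generator convergence. We do not reprove the further results of [ABK] on general Dirichlet data, regularity and Liouville theorems. We have not optimized the exponents $16$ and $27$.

## 2. Conventions and classical tools

Write $\|\cdot\|_p$ for the norm of $L^p(\mathbb P)$, $\langle g\rangle_Q$ for the mean of $g$ over $Q$, and $k_n=\sum_{l\le n}j_l$. An *$m$-cube* is a translate of $\square_m$ by an element of $3^m\mathbb Z^d$. A *coefficient* is a bounded matrix field $a=\epsilon I+k$, with $\epsilon>0$ constant and $k$ skew. Thus $V\cdot aV=\epsilon|V|^2$.

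Besides Poincaré's inequality, Lax–Milgram, the maximum principle, Schauder regularity and Itô's formula, we use the following classical facts.

**(T1) Marcinkiewicz–Zygmund.** For independent centered $Z_i$ and $p\ge2$, we have $\|\sum Z_i\|_p\le C\sqrt p\,(\sum\|Z_i\|_p^2)^{1/2}$.

**(T2) Bogovskii** [G, §III.3]. Each mean-zero $v\in L^2(\square_0)$ equals $\nabla\cdot\Phi$ for some $\Phi\in H_0^1$ with $\|\Phi\|_{H^1}\le C\|v\|_{L^2}$.

**(T3) Moser** [GT, §8.6]. Let $Q$ be a cube and $3Q$ its concentric triple. If $|a|\le\Lambda\epsilon$, $w\ge0$ and $\nabla\cdot a\nabla w\ge0$ in $3Q$, then
$$\sup_Qw\le C\Lambda^{C}\langle w^2\rangle_{3Q}^{1/2}.$$
The dependence on $\Lambda$ is polynomial because the $i$th step of Moser's iteration contributes $\Lambda^{\alpha^{-i}}$, with $\alpha=\alpha(d)>1$.

**(T4) Stampacchia.** If $v\in H_0^1(Q)$ and $\nabla\cdot a\nabla v=\nabla\cdot F$, then for $t\ge0$,
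$$\sup v\le t+C\epsilon^{-1}\|F\|_{L^\infty}|\{v>t\}|^{1/d}.$$
Indeed, put $\phi(t)=\int(v-t)_+$. Testing with $(v-t)_+$ and using the Sobolev inequality gives $\phi\le C\epsilon^{-1}\|F\|_{L^\infty}(-\phi')^{1+1/d}$. Integrating this differential inequality gives the claim.

**(T5) Martingale central limit theorem** [EK, Theorem 7.1.4]. Continuous $\mathbb R^d$-valued martingales started at $0$ converge in law to $\sqrt2\,W$ if their brackets satisfy $[M^i,M^j]_s\to2\delta_{ij}s$ in probability for each $s$.

### Negligible quantities

Fix a large integer $N$, the largest scale under consideration, and put
$$h=\lceil\log^2N\rceil .$$
Then $e^{-ch}$ is smaller than every power of $1/N$.

Call a quantity $Z$ *tame* if $\|Z\|_p\le(pN)^C$ for all $p\ge2$. Call it *negligible* if $e^{ch}Z$ is tame for some $c>0$. These bounds are always uniform in $N$ and in the scales, cubes and points involved. **The letter $\omega$ denotes any negligible quantity**, random or not, and may change at each occurrence.

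We use three elementary rules.

- Products, averages, and sums of $N^C$ tame quantities are tame. A tame quantity times a negligible one is negligible, and so is $|\omega|^{1/2}$.
- A maximum of $e^{CN}$ tame (or negligible) quantities is tame (or negligible). To see this, use the moment of order $p+N$.
- Outside an event of probability $e^{-N}$, a tame quantity is at most $N^C$ and a negligible one is at most $1/N$. This is Markov's inequality with $p=N$.

By (J4) the shells are centered. By (J3) and a union bound, for $p\ge2$ and $i=0,1,2$,
$$\big\|\,\|\nabla^ij_l\|_{L^\infty(\square_n)}\big\|_p\le C3^{-il}\sqrt{p+(n-l)_+}\,.\tag{2.1}$$
In particular, $\|k_n\|_{L^\infty(\square_N)}$ is tame for $n\le2N$.

## 3. The variational quantity

The quadratic form below comes from the variational principles of [CG, FP] and the subadditive approach of [AS, AKM, AK1]. We prove all the properties we need.

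For a cube $Q$, let $\mathrm{Pot}(Q)=\nabla H_0^1(Q)$, and let $\mathrm{Sol}(Q)$ be the orthogonal complement of $\nabla H^1(Q)$ in $L^2$. Fields in either space have mean zero, and extension by zero maps them into the corresponding space of any larger cube. For a coefficient $a=\epsilon I+k$ and $y,z\in\mathbb R^d$, define
$$A(Q,a;y,z)=\min\Big\{\big\langle\epsilon|F|^2+\epsilon^{-1}|G+kF|^2\big\rangle_Q:\ F\in y+\mathrm{Pot}(Q),\ G\in z+\mathrm{Sol}(Q)\Big\}.$$
This is a nonnegative quadratic form, whose $2d\times2d$ matrix we denote by $A(Q,a)$. It is invariant under dilations of space. Gluing minimizers shows that it is *subadditive*: it is at most its average over a partition into equal subcubes.

For $\lambda>0$ and a constant skew matrix $\kappa$, the definition gives
$$\begin{aligned}A(Q,a/\lambda;y,z)&=A(Q,a;\lambda^{-1/2}y,\lambda^{1/2}z),\\ A(Q,a+\kappa;y,z)&=A(Q,a;y,z+\kappa y),\\ A(Q,a^t;y,z)&=A(Q,a;-y,z).\end{aligned}\tag{3.1}$$
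For a skew field $\kappa$, the triangle inequality gives
$$A(Q,a+\kappa)\le\big(1+\epsilon^{-1}\|\kappa\|_{L^\infty(Q)}\big)^2A(Q,a).\tag{3.2}$$

**Duality.** Let $\mathcal H(Q)=\{\nabla u:u\in H^1(Q),\ \nabla\cdot a\nabla u=0\}$. Then
$$J(Q,a;y,z):=A(Q,a;y,z)-2y\cdot z=\max_{V\in\mathcal H(Q)}\big\langle2z\cdot V-2y\cdot aV-\epsilon|V|^2\big\rangle_Q .\tag{3.3}$$
Indeed, admissible pairs satisfy $\langle F\cdot G\rangle_Q=y\cdot z$. Expanding the square gives $J=\epsilon^{-1}\min\langle|G-a^tF|^2\rangle_Q$. So $\epsilon J$ is the squared distance from $z-a^ty$ to $\mathrm{Sol}(Q)+a^t\mathrm{Pot}(Q)$. The orthogonal complement of that space is $\mathcal H(Q)$, which proves (3.3).

Let $V_Q$ be the maximizer. Since (3.3) is a quadratic maximization,
$$\epsilon\langle|V_Q|^2\rangle_Q=J,\qquad\langle V_Q\rangle_Q=\tfrac12\partial_zJ,\qquad\langle aV_Q\rangle_Q=-\tfrac12\partial_yJ .\tag{3.4}$$
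At any $V\in\mathcal H(Q)$, the functional in (3.3) has the value $J-\epsilon\langle|V-V_Q|^2\rangle_Q$. Maximizing over multiples of $V$ gives
$$\big|z\cdot\langle V\rangle_Q-y\cdot\langle aV\rangle_Q\big|^2\le J(Q,a;y,z)\,\epsilon\langle|V|^2\rangle_Q .\tag{3.5}$$
Summing this over $(y,z)=(e_i,0)$ and $(0,e_i)$, we get
$$|\langle V\rangle_Q|^2+|\langle aV\rangle_Q|^2\le\operatorname{tr}A(Q,a)\;\epsilon\langle|V|^2\rangle_Q .\tag{3.6}$$

**Diffusivity and contrast.** By (J4) and the last line of (3.1), for $0\le m\le N$ there are numbers $s_m,r_m$ such that
$$\mathbb EA(\square_m,\nu I+k_{m+h};y,z)=s_m|y|^2+r_m|z|^2 .$$
Since $J\ge0$, we have $s_mr_m\ge1$. Constant trial fields give $s_m\le C(m+h)$ and $r_m\le\nu^{-1}$. Define
$$\lambda_m=\sqrt{s_m/r_m},\qquad\theta_m=\sqrt{s_mr_m}\ge1 .$$
These numbers depend on $N$ through $h$, and $\theta_m$, $\lambda_m^{\pm1}$ are tame.

**Adding a slowly varying field.** Let $m\le M\le N$. Call a random skew field $\kappa$ on $\square_M$ *$m$-slow* if
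$$K:=\|\kappa\|_{L^\infty(\square_M)}\ \text{ is tame and }\ 3^m\|\nabla\kappa\|_{L^\infty(\square_M)}\ \text{ is negligible}.$$
By (2.1), $k_{M+h}-k_{m+h}$ is $m$-slow. Given an $m$-slow $\kappa$ and a number $\lambda$ with $\lambda^{\pm1}$ tame, put
$$a_0=(\nu I+k_{m+h})/\lambda,\qquad a=a_0+\kappa/\lambda .$$
On an $m$-cube $Q\subset\square_M$, the field $\kappa-\langle\kappa\rangle_Q$ is uniformly negligible. Applying (3.2) in both directions, and then (3.1), gives
$$A(Q,a;y,z)=A\big(Q,a_0;y,z+\lambda^{-1}\langle\kappa\rangle_Qy\big)+\omega\,(|y|^2+|z|^2),\tag{3.7}$$
uniformly in $y,z$.

**Lemma 2 (averaging).** *Let $M=m+3h\le N$, $\lambda=\lambda_m$ and $D=K/\lambda+K^2/\lambda^2$. For every $(m+2h)$-cube $R\subset\square_M$ and every unit vector $e$,*
$$\big|\operatorname{avg}_{Q\subset R}A(Q,a)-\theta_mI\big|\le C\theta_mD+\omega,\tag{3.8}$$
$$J(R,a;e,e)\le4(\theta_m-1)+C\theta_mK^2/\lambda^2+\omega .\tag{3.9}$$
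*The average is over the $m$-cubes in $R$.*

*Proof.* By (3.1), $\mathbb EA(Q,a_0)=\theta_mI$. Group the $m$-cubes of $R$ into $3^{dh}$ blocks of side $3^{m+h}$. By (J1) and (J2), the blocks fall into $C$ families, within each of which the restrictions of $a_0$ are independent. The matrices $A(Q,a_0)$ are tame, so (T1) gives
$$\operatorname{avg}_{Q\subset R}A(Q,a_0)=\theta_mI+\omega .$$
By (3.7), $|A(Q,a)-A(Q,a_0)|\le2D\operatorname{tr}A(Q,a_0)+\omega$. Averaging proves (3.8).

Next, $e\cdot\langle\kappa\rangle_Qe=0$ and $J$ is a nonnegative quadratic form. So (3.7) also gives
$$J(Q,a;e,e)\le2J(Q,a_0;e,e)+2K^2\lambda^{-2}\operatorname{tr}A(Q,a_0)+\omega .$$
Averaging and subadditivity prove (3.9). ∎

## 4. Propagation of upper bounds

Say that *scale $m$ obeys $(\theta,\lambda)$* if $s_m\le\theta\lambda$ and $r_m\le\theta/\lambda$. Since $1/r_m\le\lambda_m\le s_m$, this implies
$$\theta_m\le\theta,\qquad\lambda/\theta\le\lambda_m\le\theta\lambda .\tag{4.1}$$

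**Lemma 3 (propagation).** *Suppose scale $m$ obeys $(\theta,\lambda)$, with $1\le\lambda\le N$. Let $1\le H\le\lambda^2$ be an integer with $M=m+H\le N$. Then scale $M$ obeys*
$$\Big(\theta\big(1+Ch\lambda^{-2}+CH^2\lambda^{-4}\big),\ \sqrt{\lambda^2+2\gamma H}\Big).$$

*Proof.* Let $U=\square_M$ and $\kappa=k_{M+h}-k_{m+h}$, and fix a unit vector $e$. Call a random vector field $F$ on $U$ a *trial field* if it depends only on the shells of index greater than $m+h$, if $F(x)$ is tame, and if $3^m\nabla F(x)$ is negligible.

*Step 1: gluing.* We claim that any trial fields $F\in y+\mathrm{Pot}(U)$ and $G\in z+\mathrm{Sol}(U)$ satisfy
$$s_M|y|^2+r_M|z|^2\le\theta\,\mathbb E\big\langle\lambda|F|^2+\lambda^{-1}|G+\kappa F|^2\big\rangle_U+\omega .\tag{4.2}$$
On each $m$-cube $Q\subset U$, let $(F_Q,G_Q)$ be the minimizer for $A(Q,\nu I+k_{M+h};\langle F\rangle_Q,\langle G\rangle_Q)$. The pair equal on each $Q$ to
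$$\big(F+F_Q-\langle F\rangle_Q,\ \ G+G_Q-\langle G\rangle_Q\big)$$
is admissible on $U$. By Poincaré's inequality, $F-\langle F\rangle_Q$ and $G-\langle G\rangle_Q$ are negligible in mean square on $Q$. Using (3.7) and $\langle\kappa\rangle_Q\langle F\rangle_Q=\langle\kappa F\rangle_Q+\omega$, we obtain
$$A(U,\nu I+k_{M+h};y,z)\le\operatorname{avg}_{Q\subset U}A\big(Q,\nu I+k_{m+h};\langle F\rangle_Q,\langle G+\kappa F\rangle_Q\big)+\omega .$$
The two vectors on the right are independent of $k_{m+h}$. Taking expectations and using Jensen's inequality gives (4.2).

*Step 2: the trial fields.* We construct trial fields $F\in\mathrm{Pot}(U)$ and $G\in\mathrm{Sol}(U)$ such that
$$\begin{gathered}\mathbb E\langle|F|^2\rangle_U,\quad\mathbb E\langle F\cdot\kappa e\rangle_U,\quad\mathbb E\langle|\kappa e-G|^2\rangle_U\quad\text{all equal }\ \gamma H+O(h),\\ \mathbb E\langle|\kappa F|^2\rangle_U\le CH^2 .\end{gathered}\tag{4.3}$$
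If $H\le2h$, take $F=G=0$. Otherwise we cut off the Helmholtz decomposition of
$$b=(k_{M-h}-k_{m+h})e .$$

Let $\Phi_t$ be the kernel of $e^{t\Delta}$. Splitting the convolution over $l$-cubes and using (J1) and (T1), we get, for $0\le i\le3$,
$$\|\nabla^ie^{t\Delta}j_l(x)\|_p\le Cp\,3^{ld/2}\|\nabla^i\Phi_t\|_{L^2}\le Cp\,t^{-i/2}(9^l/t)^{d/4}.\tag{4.4}$$
For $i=2,3$ we may instead put two derivatives on $j_l$, which gives the bound $Cp\,9^{-l}t^{1-i/2}$. Use this for $t\le9^l$ and (4.4) for $t>9^l$. Then
$$\int_0^\infty\|\nabla^ie^{t\Delta}j_l(x)\|_p\,dt\le Cp\,3^{(2-i)l}\qquad(i=2,3).\tag{4.5}$$
Comparing Fourier symbols shows that $\Pi(j_le)=-\int_0^\infty\nabla\nabla\cdot e^{t\Delta}(j_le)\,dt$. So (4.5) and (T1) give $\|\Pi b(x)\|_4\le C\sqrt H$. Similarly, $\|\kappa(x)\|_4\le C\sqrt H$.

Let $t_0=3^{2M-h}$ and $\psi=\int_0^{t_0}e^{t\Delta}b\,dt$. Each shell in $b$ has $9^l/t_0\le3^{-h}$. Thus, by (4.4),
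$$-\nabla\nabla\cdot\psi=\Pi b+\omega,\qquad-\Delta\psi=b-e^{t_0\Delta}b=b+\omega .$$
By (4.5) and $\|\nabla\Phi_t\|_{L^1}\le Ct^{-1/2}$, the quantities $t_0^{-1/2}\nabla\psi$, $\nabla^2\psi$ and $3^{m+h}\nabla^3\psi$ are tame at each point.

Choose $\chi\in C_c^\infty(U;[0,1])$, equal to $1$ outside a boundary layer of width $\ell=3^{M-h/4}$, with $|\nabla^i\chi|\le C\ell^{-i}$ for $i=1,2$. Set
$$F=-\nabla(\chi\,\nabla\cdot\psi),\qquad G_i=\sum_n\partial_n\big(\chi\,(\partial_i\psi_n-\partial_n\psi_i)\big).$$
Then $F\in\mathrm{Pot}(U)$. Also $G\in\mathrm{Sol}(U)$, because it is the divergence of a compactly supported skew matrix. Since $\sqrt{t_0}/\ell=3^{-h/4}$ and $M>m+2h$, both are trial fields, and
$$F=\chi\,\Pi b+\omega,\qquad G=\chi\,(b-\Pi b)+\omega .$$

The boundary layer has negligible relative volume, so we may replace $\chi$ by $1$ when checking (4.3). By (J5),
$$\mathbb E[b\cdot\Pi b]=\mathbb E|\Pi b|^2=\gamma H+O(h).$$
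The remainder $\kappa e-b$ is centered, is independent of $b$, and has variance at most $Ch$. This proves the first line of (4.3). The second follows from the fourth moment bounds above.

*Step 3: conclusion.* Apply (4.2) to the pairs $(e,-G)$ and $(\lambda^{-2}F,e)$. Put $\zeta=\gamma H/\lambda^2$. Since $e\cdot\kappa F=-F\cdot\kappa e$, (4.3) gives
$$s_M\le\theta\lambda\,(1+\zeta+Ch\lambda^{-2}),\qquad r_M\le\theta\lambda^{-1}(1-\zeta+Ch\lambda^{-2}+C\zeta^2).$$
Now use $\zeta\le\gamma$, together with $1+\zeta\le(1+\zeta^2)\sqrt{1+2\zeta}$ and $1-\zeta\le1/\sqrt{1+2\zeta}$. ∎

## 5. Contraction of the contrast

**Lemma 4 (contraction).** *If $M=m+3h\le N$ and $\lambda_m\ge h^2$, then*
$$\theta_M-1\le(1-c)(\theta_m-1)+C\theta_mh^3\lambda_m^{-2}.$$

*Proof.* Write $\theta=\theta_m$, $\lambda=\lambda_m$ and $U=\square_M$. We use Lemma 2 with $\kappa=k_{M+h}-k_{m+h}$, so that $a=(\nu I+k_{M+h})/\lambda$ and $\epsilon=\nu/\lambda$. By (2.1), $\|K\|_4\le Ch^{3/2}$. Hence
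$$\mathbb ED^2\le Ch^3\lambda^{-2}.\tag{5.1}$$
Fix a unit vector $e$ and abbreviate $J(\cdot)=J(\cdot,a;e,e)$. Below, $Q$ ranges over the $m$-cubes of $U$, and $R$ over its $(m+2h)$-cubes.

*Step 1: the additivity defect.* Let $V$ be the maximizer for $J(U)$. Let $\tilde V$ equal, on each $Q$, the maximizer for $J(Q)$. Evaluating the functional (3.3) at $V|_Q\in\mathcal H(Q)$ and averaging over $Q$ gives
$$\Gamma:=\epsilon\langle|V-\tilde V|^2\rangle_U=\operatorname{avg}_QJ(Q)-J(U).$$
By (3.7) and independence,
$$\mathbb EJ(Q)=2(\theta-1)+\theta\lambda^{-2}\,\mathbb E|\langle\kappa\rangle_Qe|^2+\omega .\tag{5.2}$$
Also $\mathbb EJ(U)=s_M/\lambda+r_M\lambda-2\ge2(\theta_M-1)$. Therefore
$$0\le\mathbb E\Gamma\le2(\theta-\theta_M)+C\theta h\lambda^{-2}.\tag{5.3}$$

*Step 2: averages on the middle cubes.* Put
$$P=(\theta-1)e,\qquad E=V-P,\qquad B=aV+P .$$
Thus $E$ is a gradient and $B$ is divergence-free. We claim that
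$$S:=\operatorname{avg}_R\big(|\langle E\rangle_R|^2+|\langle B\rangle_R|^2\big)\le C\theta\Gamma+C\theta^2D^2+\omega .\tag{5.4}$$
By (3.4) and (3.8),
$$|\langle\tilde V\rangle_R-P|+|\langle a\tilde V\rangle_R+P|\le C\theta D+\omega .$$
Apply (3.6) to $V-\tilde V$ on each $Q\subset R$. Then Cauchy–Schwarz and (3.8) give
$$|\langle V-\tilde V\rangle_R|^2+|\langle a(V-\tilde V)\rangle_R|^2\le\big(C\theta(1+D)+\omega\big)\,\epsilon\langle|V-\tilde V|^2\rangle_R .$$
So $S\le C\theta(1+D)\Gamma+C\theta^2D^2+\omega$. This gives (5.4) when $D\le1$. When $D>1$, use in addition $\Gamma\le\operatorname{avg}_QJ(Q)\le C\theta D+\omega$.

*Step 3: the div-curl estimate.* Rescale $U$ to the unit cube, so that the cubes $R$ have side $3^{-h}$. By (3.4), the $L^2$ norms of $E$ and $B$ are tame. Comparing a vector field $\Phi\in H^1$ with its averages on the cubes $R$ gives, uniformly in $\Phi$,
$$\Big|\int\Phi\cdot E\Big|+\Big|\int\Phi\cdot B\Big|\le C\sqrt S\,\|\Phi\|_{L^2}+\omega\,\|\nabla\Phi\|_{L^2}.\tag{5.5}$$
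Write $E=\nabla v$ with $\int v=0$. Taking $\Phi$ from (T2) in (5.5) gives $\|v\|_{L^2}\le C\sqrt S+\omega$.

Fix $\chi\in C_c^\infty(\square_0;[0,1])$ with $\chi=1$ on $\square_{-1}$. Since $\nabla\cdot B=0$, (5.5) with $\Phi=v\nabla\chi$ gives
$$\int\chi\,E\cdot B=-\int v\nabla\chi\cdot B\le CS+\omega .$$
The identity $\epsilon|V|^2=V\cdot aV$ can be rewritten as
$$\epsilon|V|^2+|P|^2=E\cdot B+P\cdot(B-E).$$
Integrate it against $\chi$. By (5.5) with $\Phi=\chi P$, the last term contributes at most $C|P|\sqrt S+\omega$. Young's inequality then yields
$$\epsilon\int\chi|V|^2+|P|^2\le CS+\omega .\tag{5.6}$$

*Step 4: conclusion.* Combine (5.4) and (5.6) with $|\tilde V|^2\le2|V|^2+2|V-\tilde V|^2$ and the first identity in (3.4). In the original coordinates, this gives
$$\operatorname{avg}_{Q\subset\square_{M-1}}J(Q)+(\theta-1)^2\le C\theta\Gamma+C\theta^2D^2+\omega .$$
By (5.2), the left side has expectation at least $\theta^2-1+\omega$, and $\theta^2-1\ge\theta(\theta-1)$. Insert (5.1) and (5.3) and divide by $\theta$. For some constant $C_0\ge2$, we obtain
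$$\theta-1\le C_0(\theta-\theta_M)+C\theta h^3\lambda^{-2}.$$
Rearranging proves the lemma with $c=1/C_0$. ∎

## 6. The effective diffusivity

**Proposition 5.** *For large $N$ and $N/2\le m\le N$,*
$$\theta_m\le1+Ch^6/N,\qquad\big|\lambda_m-\sqrt{2\gamma m}\big|\le Ch^8 .$$

*Proof.* *Step 1: rough bounds.* Put $\mu_m=(h^2+2\gamma m)^{1/2}$. Since $s_0\le Ch$ and $r_0\le\nu^{-1}$, scale $0$ obeys $(Ch,\mu_0)$. This is a wasteful bound, but its second entry is large, which makes the errors in Lemma 3 summable.

Go from $0$ to any $m\le N$ by Lemma 3. From scale $n$ take a step of length $H=\lceil\mu_n\rceil$, shortening the last step if necessary. Such a step replaces $\mu_n$ by $\mu_{n+H}$, and multiplies the first entry by at most $1+Ch\mu_n^{-2}$. Each full step increases $\mu_n$ by at least $c$. So the product of these factors is at most
$$\exp\Big(Ch\sum_{i\ge0}(h+ci)^{-2}\Big)\le C .$$
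Thus scale $m$ obeys $(Ch,\mu_m)$. By (4.1),
$$\theta_m\le Ch,\qquad c\sqrt m/h\le\lambda_m\le Ch\sqrt m\qquad(\tfrac12\sqrt N\le m\le N).\tag{6.1}$$

*Step 2: the contrast.* In this range, Lemma 4 gives $\theta_{n+3h}-1\le(1-c)(\theta_n-1)+Ch^6/n$. Apply this $h$ times, starting from $n=m-3h^2$. Since $(1-c)^hCh$ is negligible,
$$\theta_m\le1+Ch^6/m\qquad(\sqrt N\le m\le N).\tag{6.2}$$

*Step 3: the constant.* Let $m\ge\sqrt N$ and $H\le\lceil\sqrt m\rceil$, with $m+H\le N$. Apply Lemma 3 to the exact pair $(\theta_m,\lambda_m)$. By (6.1) and (6.2), scale $m+H$ obeys $(1+Ch^6/m,\sqrt{\lambda_m^2+2\gamma H})$. So (4.1) and (6.1) give
$$|\lambda_{m+H}^2-\lambda_m^2-2\gamma H|\le Ch^8 .$$
Any $m\in[N/2,N]$ is reached from $\lceil\sqrt N\rceil$ in at most $C\sqrt N$ such steps. The initial value of $\lambda^2$ is at most $Ch^2\sqrt N$. Hence $|\lambda_m^2-2\gamma m|\le Ch^8\sqrt N$, which gives the claim. ∎

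## 7. Pointwise homogenization

The next lemma is deterministic. Its constants may also depend on $C_1$.

**Lemma 6.** *Let $a$ be a coefficient on $\square_0$ with $\epsilon^{-1}+\|a\|_{L^\infty}\le N^{C_1}$. Partition $\square_0$ into cubes $R$ of side $\rho=3^{-h}$. Suppose that, for every $R$ and every unit vector $e$,*
$$J(R,a^t;e,e)\le\eta^2\le1,\qquad|A(R,a^t)|\le C_1 .$$
*Let $\bar u\in C^2(\overline{\square}_0)$, and let $u\in\bar u+H_0^1$ solve $\nabla\cdot a\nabla u=\Delta\bar u$. Then, for large $N$,*
$$\|u-\bar u\|_{L^\infty}\le C(\eta\log N+N^{-1})\,\|\bar u\|_{C^2}.$$

*Proof.* Assume $\|\bar u\|_{C^2}=1$. The function $v=u-\bar u\in H_0^1$ solves
$$\nabla\cdot a\nabla v=\nabla\cdot(I-a)\nabla\bar u .\tag{7.1}$$
Put $C_2=d(2C_1+1)$, and let $\Sigma\subset\square_0$ be any measurable set with $|\Sigma|\ge N^{-C_2}$. We first bound $\langle v\rangle_\Sigma$.

*Step 1: duality.* Let $g\in H_0^1(\square_0)$ solve
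$$-\nabla\cdot a^t\nabla g=\mathbf 1_\Sigma/|\Sigma| .$$
The right side is the divergence of a field bounded by $N^{C_2}$, obtained by integrating in $x_1$. So the maximum principle, (T4) and the energy estimate give $0\le g\le N^C$ and $\|\nabla g\|_{L^2}\le N^C$.

Define two piecewise constant functions and a number by
$$w=\big(\epsilon\langle|\nabla g|^2\rangle_R\big)^{1/2}\quad\text{and}\quad g^*=\sup_Rg\quad\text{on each }R,\qquad S=\int w .$$
On any subcube of side at most $3\rho$, subtract from $g$ the solution of the same equation with zero boundary values on that subcube. What remains is $a^t$-harmonic. By (T4) and the energy estimate, the subtracted function and the root mean square of its gradient are at most $N^C\rho$. Hence (3.5), applied to $a^t$, gives on each $R$
$$|\langle(I-a^t)\nabla g\rangle_R|\le\eta w+\omega,\qquad|\langle\nabla g\rangle_R|\le Cw+\omega .$$
Test (7.1) with $g$, and replace $\nabla\bar u$ by its averages on the cubes $R$. This gives
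$$\langle v\rangle_\Sigma=\int\nabla\bar u\cdot(I-a^t)\nabla g\le C\eta S+\omega .\tag{7.2}$$
In the same way,
$$\int g=-\int x_1\partial_1g\le CS+\omega .\tag{7.3}$$

*Step 2: the bound $S\le C\log N$.* If $3R\subset\square_0$, apply (T3) to the absolute deviation from its mean of the harmonic part of $g$ on $3R$. With Poincaré's inequality, this gives
$$\operatorname{osc}_Rg\le N^C\rho\,\big(1+\langle|\nabla g|^2\rangle_{3R}^{1/2}\big).$$
The remaining cubes have total volume at most $C\rho$, and $g\le N^C$ on them. Therefore $\int g^*\le\int g+\omega$.

Testing the equation for $g$ with $\log(1+g)$ gives
$$\int\frac{w^2}{1+g^*}\le\epsilon\int\frac{|\nabla g|^2}{1+g}=\langle\log(1+g)\rangle_\Sigma\le C\log N .$$
By Cauchy–Schwarz and (7.3),
$$S^2\le\int\frac{w^2}{1+g^*}\int(1+g^*)\le C(1+S)\log N .$$
Thus $S\le C\log N$.

*Step 3: conclusion.* By (7.2), $\langle v\rangle_\Sigma\le t_1:=C\eta\log N+N^{-1}$ whenever $|\Sigma|\ge N^{-C_2}$. It follows that $|\{v>t_1\}|<N^{-C_2}$. Applying (T4) to (7.1) gives
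$$\sup v\le t_1+CN^{2C_1-C_2/d}=t_1+C/N .$$
The same argument applies to $-v$. ∎

We now apply the lemma to the drift. Set
$$\sigma_N=\lambda_{N-3h},\qquad Y_s=3^{-N}X_{9^Ns/\sigma_N},$$
and let $\mathcal L_N$ be the generator of $Y$. By Proposition 5,
$$|\sigma_N-\sqrt{2\gamma N}|\le Ch^8 .\tag{7.4}$$

**Proposition 7.** *Let $N$ be large and $2\le\xi\le N/h^{13}$. Put $\mathcal E=h^4\sqrt{\xi/N}$. There is an event $\mathcal G_N(\xi)$, of probability at least $1-Ce^{-\xi}$, on which the following holds. For every polynomial $\bar u$ there is $u\in C^2(\square_0)$ with*
$$\mathcal L_Nu=\Delta\bar u\ \text{ in }\square_0,\qquad\|u-\bar u\|_{L^\infty(\square_0)}\le\mathcal E\,\|\bar u\|_{C^2(\square_0)} .$$

*Proof.* Let $m=N-3h$ and
$$\kappa=k_N-k_{m+h}+\sum_{l>N}\big(j_l-j_l(0)\big),\qquad a=(\nu I+k_{m+h}+\kappa)/\sigma_N .$$
After rescaling $\square_N$ to $\square_0$, we have $\mathcal L_N=\nabla\cdot a\nabla$. By (2.1), $\kappa$ is $m$-slow on $\square_N$, and $\|K\|_p\le Ch^{3/2}\sqrt p$. Taking $p=\xi$ shows that $K^2\le Ch^3\xi$ outside an event of probability $e^{-\xi}$.

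By (J4), Lemma 2 also applies to $a^t$. Combine it with Proposition 5 and subadditivity. With probability at least $1-Ce^{-\xi}$, all the hypotheses of Lemma 6 then hold with $\eta^2=Ch^6\xi/N$. That lemma gives the estimate, and Schauder theory gives $u\in C^2(\square_0)$. ∎

## 8. The diffusion

### 8.1 A crude moment bound

**Lemma 8.** *There is a random variable $Z\ge1$, with $\|Z\|_p\le C\sqrt p$ for $p\ge2$, such that almost surely the process started at $0$ does not explode and*
$$\mathbf E^0|X_t|^4\le Ct^2(Z\log t)^C\qquad(t\ge10).$$

*Proof.* The generator of $X$ is $\nabla\cdot a\nabla$, with $a=\nu I+\sum_l(j_l-j_l(0))$. By (2.1), the $L^p(\mathbb P)$ norm of $\|a\|_{L^\infty(\square_n)}$ is at most $Cn^{3/2}\sqrt p$ for $n\ge1$. So $Z=C\sum_{n\ge1}n^{-3}\|a\|_{L^\infty(\square_n)}$ has the stated moments, and
$$\Lambda:=\nu^{-1}\|a\|_{L^\infty(B_L)}\le Z\log^3L\qquad(L\ge3).$$

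Let $\tau_L$ be the exit time from $B_L$, and put $w(x)=\mathbf E^xe^{-\tau_L/t}$. Then $0\le w\le1$ and $w=t\nabla\cdot a\nabla w$ in $B_L$. For a cutoff $\chi$, testing with $\chi^2w$ gives
$$\int\chi^2w^2\le t\Lambda^2\int|\nabla\chi|^2w^2 .$$
Put $\ell=2\Lambda\sqrt t$. It follows that $\int_{B_r}w^2\le\frac14\int_{B_{r+\ell}}w^2$ whenever $r+\ell\le L$. If $L\ge\ell$, iteration gives $\langle w^2\rangle_{B_\ell}\le Ce^{-cL/\ell}$. By (T3),
$$\mathbf P^0[\tau_L\le t]\le e\,w(0)\le C\Lambda^Ce^{-cL/\ell}\le C(Z\log L)^C(\sqrt t/L)^5 .$$
The final bound also holds trivially if $L<\ell$. Letting $L\to\infty$ excludes explosion. Integrating against $4L^3\,dL$ over $L\ge\sqrt t$ gives the moment bound. ∎

### 8.2 Exit times

Work on $\mathcal G_N(\xi)$, and note that $\mathcal E\le h^{-5/2}$. Let $\tau$ be the exit time of $Y$ from $B_{1/3}$. Apply Proposition 7 to linear functions and to $|\cdot-x|^2$. Itô's formula gives, for $x\in B_{1/3}$ and every bounded stopping time $S\le\tau$,
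$$\big|\mathbf E^xY_S-x\big|+\big|\mathbf E^x|Y_S-x|^2-2d\,\mathbf E^xS\big|\le C\mathcal E .\tag{8.1}$$

Let $x\in B_{1/4}$, and let $S_1$ be the first time that $|Y-x|=1/h$. Put $s_1=1/(8dh^2)$ and take $S=S_1\wedge s_1$ in (8.1). For large $N$,
$$\mathbf P^x[S_1\le s_1]\le h^2(2ds_1+C\mathcal E)\le\tfrac12 .$$
Hence $\mathbf E^xe^{-h^2S_1}\le1-c$.

Starting from $0$, the process makes at least $\lfloor h/4\rfloor$ successive displacements of length $1/h$ before time $\tau$, each beginning in $B_{1/4}$. The strong Markov property gives $\mathbf E^0e^{-h^2\tau}\le e^{-ch}$. Therefore
$$\mathbf P^0[\tau\le sh^{-2}]\le e^{s-ch}\qquad(s>0).\tag{8.2}$$

### 8.3 Proof of Theorem 1(b) and (c)

Put $t_N=9^N/(\sigma_Nh^2)$. By (7.4), $t_{N+1}/t_N\to9$. Given a large $t$, choose $N$ with $t_{N-1}<t\le t_N$, and set $T=t\sigma_N9^{-N}$. Then $\log t=N\log9+O(\log N)$, and
$$\frac1{10h^2}\le T\le\frac1{h^2},\qquad\frac{Y_{Ts}}{\sqrt T}=\frac{X_{ts}}{\sqrt{\sigma_Nt}},\qquad\big|\sigma_N-\sqrt{c_*\log t}\big|\le Ch^8 .\tag{8.3}$$

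For (b), we may assume that $t$ is large and $\xi\ge2$, since otherwise the claim follows by enlarging $C$. As $h\asymp(\log\log t)^2$, the hypothesis on $\xi$ then implies $\xi\le N/h^{13}$.

The event $\mathcal G_N(\xi)\cap\{Z\le N\}$ has probability at least $1-Ce^{-\xi}$. On this event, Lemma 8 gives $\mathbf E^0|Y_T|^4\le N^C$, and (8.2) gives $\mathbf P^0[\tau\le T]\le e^{1-ch}$. Use (8.1) with $S=T\wedge\tau$, and remove the stopping by Cauchy–Schwarz. We obtain
$$|\mathbf E^0Y_T|+\big|\mathbf E^0|Y_T|^2-2dT\big|\le C\mathcal E .$$
By (8.3),
$$\mathrm{Err}_t\le C\sigma_NT^{-1}\mathcal E+Ch^8\le Ch^6\sqrt\xi+Ch^8\le C(\log\log t)^{16}\sqrt\xi .$$
This proves (b).

For (c), Lemma 8 gives $\|\mathrm{Err}_t\|_{2p}\le C_p(\log t)^C$, which settles bounded $t$. For large $t$, integrate the tail bound (b) over $1\le\xi\le\sqrt{\log t}$. This contributes at most $C_p(\log\log t)^{16}$ to $\|\mathrm{Err}_t\|_p$. By Hölder's inequality, the remaining event contributes at most $C_p(\log t)^Ce^{-\sqrt{\log t}/(2p)}\le C_p$. ∎

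### 8.4 Proof of Theorem 1(a)

By stationarity we may assume $X_0=0$. By Borel–Cantelli, almost surely $\mathcal G_N(\sqrt N)$ holds for all large $N$. Fix such an environment. Let $t\to\infty$, with $N$ and $T$ as in (8.3). Now $\mathcal E=h^4N^{-1/4}$, so $h^2\mathcal E\to0$.

Put $\hat Y_s=T^{-1/2}Y_{Ts}$ and $\hat\tau=\tau/T$. By (8.2), $\hat\tau\to\infty$ in probability. Let $u_i$ and $u_{ij}$ be the functions given by Proposition 7 for $\bar u=x_i$ and $\bar u=x_ix_j$. Then
$$M^i_s=\frac{u_i(Y_{Ts\wedge\tau})-u_i(0)}{\sqrt T},\qquad M^{ij}_s=\frac{u_{ij}(Y_{Ts\wedge\tau})-u_{ij}(0)}{T}-2\delta_{ij}(s\wedge\hat\tau)$$
are continuous martingales. Set
$$\mathcal R_s=M^i_sM^j_s-M^{ij}_s-2\delta_{ij}(s\wedge\hat\tau).$$
Proposition 7 gives, uniformly in $s$,
$$|M^i_s-\hat Y^i_{s\wedge\hat\tau}|+|\mathcal R_s|\le Ch^2\mathcal E\to0 .\tag{8.4}$$
Taking expectations with $i=j$ shows that $\mathbf E^0(M_s^i)^2\le2s+1$ for large $t$.

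Decompose $\mathcal R=\mathcal M+\mathcal B$, where $\mathcal M$ is a martingale and
$$\mathcal B_s=[M^i,M^j]_s-2\delta_{ij}(s\wedge\hat\tau).$$
The expected total variation of $\mathcal B$ on $[0,s]$ is at most $4s+1$. Itô's formula for $\mathcal R^2$ and (8.4) give
$$\mathbf E^0\mathcal M_s^2=\mathbf E^0\mathcal R_s^2-2\,\mathbf E^0\!\int_0^s\mathcal R\,d\mathcal B\to0 .$$
Thus $\mathcal B_s=\mathcal R_s-\mathcal M_s\to0$ in probability, and so $[M^i,M^j]_s\to2\delta_{ij}s$ in probability. By (T5), (8.4) and $\hat\tau\to\infty$, we conclude that $\hat Y\Rightarrow\sqrt2\,W$.

Finally, take $t=\varepsilon^{-2}$. By (8.3),
$$|\log\varepsilon^2|^{-1/4}\,\varepsilon X_{s/\varepsilon^2}=\Big(\frac{\sigma_N}{\sqrt{\log t}}\Big)^{1/2}\hat Y_s ,$$
and the prefactor tends to $c_*^{1/4}$. This proves (a). ∎
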